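\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\RGp}{\mathrm{R}\Gamma_{\mathrm{pris}}}
\newcommand{\tH}{\widehat{H}}

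\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Twisted THH and a Lefschetz formula]{Twisted topological Hochschild homology and a Lefschetz formula in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Twisted topological Hochschild homology (THH) is an equivariant form of THH which applies in particular to rings with an automorphism. We compute its underlying homotopy ring for regular rings with isolated fixed points, including number rings with a nontrivial automorphism, and find that it satisfies B\"okstedt periodicity. Our main theorem is a Lefschetz formula for absolute prismatic cohomology. Let a $p$-group act on a regular projective scheme over a complete local ring, freely away from the closed fiber. We show that prismatic cohomology is finitely generated modulo cohomologically trivial complexes, and that its character is the Euler characteristic of twisted THH. This gives a cohomological construction of the Artin representation of a totally wildly ramified extension in mixed characteristic. We also use twisted THH to compute the geometric fixed points of the algebraic K-theory of the associated twisted group rings.
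\end{abstract}

\maketitle

\section{Introduction}

Trace methods approach the algebraic K-theory of a ring $A$ through the maps
\[
K(A)\to \TC(A)\to \THH(A)
\]
to topological cyclic homology and topological Hochschild homology (THH). Most computations by these methods start from B\"okstedt's periodicity theorem $\THH_*(\FF_p)\cong \FF_p[u]$, where $|u|=2$ \cite{Bok}. Lindenstrauss and Madsen computed THH of number rings, for which periodicity fails \cite{LMa}. Bhatt, Morrow, and Scholze used B\"okstedt's theorem to construct motivic filtrations on THH and its Tate constructions \cite{BMS}. The graded pieces are described by absolute prismatic cohomology \cite{BL}, which extends crystalline cohomology to mixed characteristic.

Angeltveit, Blumberg, Gerhardt, Hill, Lawson, and Mandell introduced $C_n$-twisted THH as the norm from $C_n$ to the circle \cite{twTHH}. It receives a trace map from equivariant algebraic K-theory, see \cite{CGK}. Suppose that a generator of $C_n$ acts on a commutative ring $A$ by $\sigma$. The twisted THH of the fixed point Green functor of $A$ then has underlying spectrum $\THH(A;\sigma)$, the THH of $A$ with coefficients in the bimodule twisted by $\sigma$. Adamyk, Gerhardt, Hess, Klang, and Kong \cite{AGHKK} and Van Niel \cite{VN} develop tools for twisted THH, and apply them to Real bordism and to certain Eilenberg--Mac Lane spectra; see also \cite{CGKW}. In this paper we treat regular rings, such as rings of integers with their Galois actions, and show that twisted THH measures ramification.

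We begin with a computation. Write $I_\sigma$ for the ideal generated by all $\sigma(a)-a$.

\begin{theorem}\label{thm:period}
Let $\sigma$ be an automorphism of a regular Noetherian ring $A$. If $A/I_\sigma$ is Artinian and its residue fields are perfect of positive characteristic, then
\[
\THH_*(A;\sigma)\cong (A/I_\sigma)[u],\qquad |u|=2.
\]
\end{theorem}

This applies to every nontrivial automorphism of the ring of integers of a number field. Since $A/I_\sigma$ is the ring of functions on the fixed scheme, the theorem suggests that twisted THH is the geometric side of a Lefschetz formula. The natural candidate for the cohomological side is the absolute prismatic cohomology $\RGp(X)$. It is not finitely generated, even for $X=\Spec\ZZ_p$, so it has no traces in the usual sense. Our main theorem extracts a finitely generated part from it and determines the character of that part.

Let $R$ be a complete Noetherian local ring with perfect residue field $k$ of characteristic $p$, and let $W$ be the ring of Witt vectors of $k$.

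\begin{theorem}\label{thm:main}
Let $X$ be a regular scheme, projective over $R$. Let a finite $p$-group $G$ act on $X$ over $R$, so that the fixed scheme $X^\sigma$ of each $\sigma\neq 1$ is supported on the closed fiber.
\begin{enumerate}
\item There are a $W[G]$-lattice $M$, an integer $m$, and an equivariant map $\RGp(X)\to M[m]$ which induces an isomorphism on the Tate cohomology of every subgroup of $G$. For $\sigma\neq1$, the number $\Tr(\sigma\mid\RGp(X)):=(-1)^m\Tr(\sigma\mid M)$ is independent of these choices.
\item For $\sigma\neq 1$, the $W$-modules $\THH_j(X;\sigma)$ have finite and bounded length, and
\[
\Tr(\sigma\mid \RGp(X))=\lim_{N\to\infty}\frac{2}{N}\sum_{j\leq N}(-1)^j\len_W\THH_j(X;\sigma).
\]
\item This number is $\len_W\cO(X^\sigma)$ if $X^\sigma$ is finite. It is the intersection number of the graph of $\sigma$ with the diagonal if $R=k$. It is their localized intersection number, in the sense of Kato and Saito, if $R=W$ and $X$ is flat over $W$.
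\end{enumerate}
\end{theorem}

For $R=k$ this recovers the crystalline Lefschetz formula for automorphisms of $p$-power order. In general nothing is assumed about the singularities of the closed fiber, and the fixed schemes may be nonreduced and of positive dimension. The closest earlier results that we know are $\ell$-adic. Kato and Saito relate localized intersection numbers to conductors of $\ell$-adic cohomology \cite{KS,KS2}, and Abe realizes the lengths of isolated fixed points in equal characteristic as traces on nearby cycles \cite{Abe}. On the $p$-adic side, Hesselholt's work on the Galois cohomology of Witt vectors \cite{Hes} is a precursor of part (1).

The case of dimension one bears on a classical problem. The Artin representation of an extension of local fields is defined by its character, and its existence is proved by Brauer induction. The problem of constructing it directly goes back to Weil and Serre, see \cite{Se60}. Katz solved it in equal characteristic using the $\ell$-adic cohomology of curves \cite{Katz}. We know of no earlier cohomological construction in mixed characteristic.

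\begin{corollary}\label{cor:artin}
Let $L/L_0$ be a totally ramified Galois extension of complete discretely valued fields with residue field $k$, whose group $G$ is a $p$-group. Let $M$ be a lattice as in Theorem~\ref{thm:main} for $X=\Spec\cO_L$, with $m$ odd. Removing a maximal free summand from $M[1/p]$ leaves the Artin representation of $L/L_0$.
\end{corollary}

The proof of Theorem~\ref{thm:main} uses the action of $G\times\TT$ on $\THH(X)$, where $\TT$ is the circle. The Tate construction for $\TT$ leads to prismatic cohomology. Iterated Tate constructions for a diagonal copy of $\langle\sigma\rangle$ lead to twisted THH. This second relation is a Borel version of a theorem of Chan, Gerhardt, and Klang on geometric fixed points \cite{CGK}, and is close in spirit to the localization theorem of Lipshitz and Treumann \cite{LT}. The main step compares the two by means of $\THH(X)^{tC_{p^r}}$ for large $r$.

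Finally, we return to K-theory. Let $\Phi^HK(A)$ denote the $p$-completed cofiber of the assembly map for the K-theory of the twisted group ring $A\rtimes H$, with respect to the proper subgroups of $H$. These are the geometric fixed points of the equivariant K-theory built from twisted group rings.

\begin{theorem}\label{thm:K}
Let $L/L_0$ be as in Corollary~\ref{cor:artin}, with $L$ of characteristic zero and $k$ algebraically closed. For $1\neq H\leq G$, the homotopy of $\Phi^HK(\cO_L)$ lies in positive odd degrees, and
\[
\len_W\pi_{2n-1}\Phi^HK(\cO_L)=n\sum_{\langle\sigma\rangle=H}\len(\cO_L/I_\sigma).
\]
The sum of these lengths over all $H\neq1$ is $n$ times the valuation of the different of $L/L_0$.
\end{theorem}

\subsection{Organization}
Section~\ref{sec:char} defines traces on certain infinitely generated complexes and expresses them by Tate constructions. Section~\ref{sec:THH} recalls twisted THH and the motivic filtration. In Section~\ref{sec:comp} we prove Theorem~\ref{thm:period} and a twisted Segal conjecture. Section~\ref{sec:lef} proves Theorem~\ref{thm:main}, and Section~\ref{sec:further} proves Corollary~\ref{cor:artin} and Theorem~\ref{thm:K}.

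\subsection{Notation and conventions}
We keep $R$, $k$, $W$, $X$, and $G$ as in Theorem~\ref{thm:main}. A regular scheme is the disjoint union of a $p$-torsion-free part and a part of characteristic $p$, and we may assume that only one occurs. A lattice is a $W[G]$-module which is finite free over $W$. All group actions on spectra are Borel actions; we do not compute the genuine fixed points of twisted THH. Tensor products are derived, and unlabeled ones are over $\Sph$. We identify $\TT/C_m$ with $\TT$, and write $\CC(m)$ for the character $z\mapsto z^m$. A spectrum is \emph{even} if its odd homotopy groups vanish. Except in Theorem~\ref{thm:period} and its proof, THH is $p$-completed.

\section{Characters of \texorpdfstring{$W[G]$}{W[G]}-complexes}\label{sec:char}

In this section we show how to read the character of a lattice from its Tate constructions. The procedure makes sense for many spectra which are not chain complexes.

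We work with modules over the spherical Witt vectors $\Sph_W$ \cite[Example 5.2.7]{Lurie}. This is a connective $p$-complete $E_\infty$-ring with $\pi_0=W$. Its space of maps to a $p$-complete $E_\infty$-ring $E$ is the set of ring maps $k\to\pi_0(E)/p$. We write $F$ for the automorphism of $\Sph_W$ induced by the Frobenius of $k$. We will use the Tate orbit lemma in the following form.

\begin{lemma}[{\cite[Lemma I.2.1]{NS}}]\label{lem:orbit}
If $U$ is a bounded below spectrum with an action of $C_{p^{r+1}}$ and $r\geq1$, then $(U_{hC_{p^r}})^{tC_p}\simeq0$.
\end{lemma}

\subsection{Euler characteristics}

\begin{definition}\label{def:adm}
Let $C$ be a cyclic $p$-group and $U$ an $\Sph_W$-module with $C$-action. We define \emph{admissibility} and a real number $\lambda_C(U)$ by induction on $|C|$.

If $C=1$, then $U$ is admissible if, for some $b$, the lengths of the $\pi_jU$ with $j\geq b$ are finite and bounded, and the following limit exists:
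\[
\lambda_1(U)=\lim_{N\to\infty}\frac2N\sum_{b\leq j\leq N}(-1)^j\len_W\pi_jU.
\]

If $C\neq1$, then $U$ is admissible if, for some $b$, the spectrum $\tau_{\geq b}U^{tC_p}$ has homotopy groups of finite length and is admissible for $C/C_p$. We then put
\[
\lambda_C(U)=\lambda_{C/C_p}(\tau_{\geq b}U^{tC_p}).
\]
\end{definition}

Both notions are unchanged by restriction of scalars along $F$.

\begin{proposition}\label{prop:adm}
Let $C=\langle\sigma\rangle$ be a cyclic $p$-group.
\begin{enumerate}
\item In Definition~\ref{def:adm} one may increase $b$, and $\lambda_C(U)$ does not change. If two terms of a cofiber sequence are admissible, then so is the third, and $\lambda_C$ is additive.
\item Every finitely generated $W[C]$-module $M$ is admissible. We have $\lambda_C(M)=0$ if $C=1$, and $\lambda_C(M)=\Tr(\sigma\mid M[1/p])$ if $C\neq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
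We use induction on $|C|$. For $C=1$, part (2) is clear. Part (1) holds because cutting off the long exact sequence in degree $N$ causes an error which is bounded independently of $N$.

Let $C\neq1$. By induction, a spectrum with $C/C_p$-action whose homotopy has finite total length is admissible and has $\lambda_{C/C_p}=0$. Increasing $b$ changes $\tau_{\geq b}U^{tC_p}$ by such a spectrum. For large $b$, the functor $\tau_{\geq b}(-)^{tC_p}$ preserves the given cofiber sequence up to a single module of finite length. This proves (1).

For (2), first let $M=W[C/H]$. If $H=1$, then $M^{tC_p}=0$ and the trace is zero. If $H=C=C_p$, then $\pi_*M^{tC_p}$ is $k$ in even degrees and zero in odd degrees, so $\lambda_C(M)=1$. In the remaining cases $C\neq C_p$, the subgroup $C_p$ acts trivially on $M$, and there is a $C/C_p$-equivariant cofiber sequence
\[
M_{hC_p}\to M\to\tau_{\geq0}M^{tC_p}.
\]
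By Lemma~\ref{lem:orbit} the first term is admissible with $\lambda_{C/C_p}=0$. So $\lambda_C(M)=\lambda_{C/C_p}(M)$, which is the trace by induction.

Now $k=W/p$ is admissible with $\lambda_C(k)=0$, and hence so is every module of finite length. Thus the claim for $M$ depends only on $M[1/p]$. The cyclotomic polynomials of $p$-power order are irreducible over $W[1/p]$. So each nontrivial simple $W[1/p][C]$-module is the kernel of a surjection of permutation modules, and additivity finishes the proof.
\end{proof}

\subsection{Stably finite complexes}

\begin{definition}
Let $U$ be a bounded complex of $W[G]$-modules, not necessarily finitely generated. It is \emph{cohomologically trivial} if $\tH^*(H,U)=0$ for all $H\leq G$. It is \emph{stably finite} if each $\tH^j(G,U)$ has finite length.
\end{definition}

\begin{proposition}\label{prop:lattice}
Let $U$ be stably finite. For every large $m$ there are a lattice $M$ and a map $U\to M[m]$ with cohomologically trivial cone. For any such map and any $\sigma\neq1$, the complex $U$ is admissible for $\langle\sigma\rangle$, and $\lambda_{\langle\sigma\rangle}(U)=(-1)^m\Tr(\sigma\mid M)$.
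\end{proposition}

\begin{proof}
Truncating a free resolution gives, for large $m$, a torsion-free module $N$ and a map $U\to N[m]$ whose fiber is a bounded complex of free $W[G]$-modules. Choose elements of $N$ whose norms reduce to a basis of the image of the norm on $N/p$. They define a map $E\to N$ from a free $W[G]$-module. Modulo $p$ this map is injective on the socle, hence injective. Free $k[G]$-modules are injective, so $N/p=E/p\oplus N'$, and the norm kills $N'$.

The socle $(N')^G=\tH^0(G,N/p)$ is finite dimensional. Therefore so is $N'$, which embeds in the injective hull of its socle. It follows that the map of $p$-completions $\widehat E\to\widehat N$ is injective and that its cokernel $M$ is a lattice. The module $\widehat E$ is induced, and $p$ is invertible on the cone of $N\to\widehat N$. So $U\to M[m]$ has cohomologically trivial cone. The last assertion follows from Proposition~\ref{prop:adm}.
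\end{proof}

We denote this number by $\Tr(\sigma\mid U)$. It is independent of $M$ and additive in $U$. The next lemma says that coherent cohomology contributes nothing to it.

\begin{lemma}\label{lem:coh}
If $\cF$ is a $G$-equivariant coherent sheaf on $X$, then $\RG(X,\cF)$ is stably finite, and $\Tr(\sigma\mid\RG(X,\cF))=0$ for all $\sigma\neq1$.
\end{lemma}

\begin{proof}
Let $X^\circ$ be the complement of the closed fiber, so that $X^\circ\to X^\circ/G$ is a $G$-torsor. Each $\tH^j(G,\RG(X,\cF))$ is finitely generated over $R$. Since $X$ is projective, it has a finite cover by $G$-stable affine opens. After inverting an element of the maximal ideal of $R$, the terms of the \v{C}ech complex become semilinear modules over $G$-Galois extensions, and these are cohomologically trivial. So the Tate cohomology has finite length.

The trace is additive in $\cF$. It vanishes if $\cF$ is supported on the closed fiber, because $\RG(X,\cF)$ then has finite length. Hence it factors through the Grothendieck group $G_0(X^\circ/G)$ of coherent sheaves. It also vanishes on $\cF\otimes_\ZZ\ZZ[G]$. On $G_0(X^\circ/G)$, tensoring with $\ZZ[G]$ is multiplication by a vector bundle of rank $|G|$. This differs from multiplication by $|G|$ by an operator which lowers the dimension of supports and so is nilpotent. Thus tensoring with $\ZZ[G]$ is rationally surjective, and the trace is zero.
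\end{proof}

\section{Twisted THH and the motivic filtration}\label{sec:THH}

In this section we recall the Frobenius maps of twisted THH, and the results on prismatic cohomology that we need.

\subsection{Twisted topological Hochschild homology}

Let $\sigma$ be an automorphism of a commutative ring $A$. Write $A_\sigma$ for $A$, viewed as an $A\otimes A$-algebra through $(\mathrm{id},\sigma)$. Then
\[
\THH(A;\sigma)=A_\sigma\otimes_{A\otimes A}A
\]
is an $E_\infty$-algebra over $A$, and before completion its $\pi_0$ is $A/I_\sigma$. It commutes with any $\sigma$-equivariant localization $A\to A'$, because $A'\otimes_AA'\simeq A'$. If $\sigma^n=1$, it is the realization of the twisted cyclic bar construction and carries a circle action \cite[Section 8]{twTHH}.

The following Frobenius maps are those of Lindenstrauss and McCarthy \cite{LMc} and of Krause, McCandless, and Nikolaus \cite[Theorem D]{KMN}. We describe them in the commutative case. Let $D$ be a commutative ring which is an $A\otimes A$-algebra. Divide a circle into $m$ edges. Place $A$ on each edge and $D$ on each vertex, and map each edge to its two ends by the two structure maps $A\to D$. The colimit of this diagram of $E_\infty$-rings is
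\[
Y_m(D)=\THH(A;D^{\otimes_Am}),
\]
with $C_m$ acting by rotation. The $pm$-gon is a $C_p$-cover of the $m$-gon. So the Tate diagonals of $A$ and $D$ \cite[Section III.3]{NS} assemble to a $C_m$-equivariant map of $E_\infty$-rings, natural in $D$,
\[
\varphi\colon Y_m(D)\to Y_{pm}(D)^{tC_p}.
\]

For $D=A_\sigma$ the diagram is a local system on the circle with monodromy $\sigma^m$. This has three consequences.
\begin{enumerate}
\item[(a)] For $\sigma=1$, the map $\varphi$ is the cyclotomic Frobenius of $\THH(A)$.
\item[(b)] Forgetting the $C_m$-action identifies $Y_m(A_\sigma)$ with $Y_1(A_{\sigma^m})=\THH(A;\sigma^m)$, compatibly with $\varphi$.
\item[(c)] If $\sigma^m=1$, then $Y_m(A_\sigma)\simeq\THH(A)$, and the generator of $C_m$ acts by rotation composed with $\sigma^{\pm1}$. The sign depends only on orientation conventions.
\end{enumerate}

If $A$ is a $W$-algebra and $\sigma$ is $W$-linear, then $Y_m(A_\sigma)$ is an algebra over $\THH(\Sph_W)\simeq\Sph_W$, which has trivial action. The maps $\varphi$ are $F$-semilinear. Indeed, by the universal property of $\Sph_W$ this can be checked on Teichm\"uller elements. These come from $\Sph[k^\times]$, whose Frobenius is the $p$th power map.

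Fix a finite cover of $X$ by $G$-stable affine opens. We call the $p$-completed coordinate rings of their intersections the \emph{charts} of $X$; they are regular. The spectra $\THH(X)$, $\THH(X;\sigma)$, and $Y_m(X;\sigma)$ are the finite limits over the charts of $\THH(A)$, $\THH(A;\sigma)$, and $Y_m(A_\sigma)$. By the localization property these limits compute Zariski hypercohomology.

\subsection{The motivic filtration}

Let $\cQ$ be the category of quasiregular semiperfectoid rings \cite[Section 4]{BMS} which are $p$-torsion-free, or of characteristic $p$, according to the type of $X$. Adjoining $p$-power roots of $p$ and of all elements gives each chart $A$ a functorial quasisyntomic cover, whose \v{C}ech nerve $S^\bullet$ lies in $\cQ$. For a functor $\cF$ from $\cQ$ to spectra, put $\RG(A,\cF)=\mathrm{Tot}\,\cF(S^\bullet)$. Let $\RG(X,\cF)$ be the limit over the charts. It has a $G$-action. This construction is lax symmetric monoidal, and it preserves limits and filtered colimits of uniformly bounded above functors.

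We will use the following functors on $\cQ$, where $r\geq0$ for $V_r$ and $r\geq1$ otherwise:
\[
T=\THH,\quad V_r=T^{hC_{p^r}},\quad Z_r=T^{tC_{p^r}},\quad P=T^{t\TT},\quad P_r=(S^{\CC(p^r)}\otimes T)^{t\TT}.
\]
Here $V_r$ and $Z_r$ have residual circle actions. By flat descent \cite[Section 3]{BMS}, applying $\RG(X,-)$ to $T$, $V_r$, and $Z_r$ gives the corresponding constructions on $\THH(X)$. By \cite[Lemmas II.4.1 and II.4.2]{NS},
\[
Z_{r+1}\simeq Z_1^{hC_{p^r}},\qquad P\simeq Z_r^{h\TT},\qquad P_r\simeq(S^{\CC(1)}\otimes Z_r)^{h\TT}\simeq(S^{\CC(p^{r-1})}\otimes Z_1)^{h\TT}.
\]
So the Frobenius induces $\TT$-equivariant maps $\varphi\colon V_r\to Z_{r+1}$.

\begin{lemma}\label{lem:even}
All five functors take even values on $\cQ$.
\end{lemma}

\begin{proof}
For $T$ this is \cite[Theorem 7.1]{BMS}, and it follows for $P$ and $P_r$. If $S$ is $p$-torsion-free, the same theorem shows that $\pi_*T(S)$ is $p$-torsion-free. So the spectral sequences for $V_r$ and $Z_r$ are even. If $S$ has characteristic $p$, then $P(S)/p\simeq\HH(S/\FF_p)^{t\TT}$ is even \cite[Theorem 6.7]{BMS}. So $\pi_*P(S)$ and its subring $\pi_*T(S)^{h\TT}$ are $p$-torsion-free. In this case $T(S)$ is equivariantly a $\ZZ$-algebra \cite[Section IV.4]{NS}, so the Euler class of $\CC(p^r)$ is $p^r$ times that of $\CC(1)$. It is therefore a nonzerodivisor, and the quotients by it are $Z_r(S)$ and $V_r(S)$.
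\end{proof}

For an even functor $E$ we write
\[
\Fil^nE=\RG(X,\tau_{\geq2n}E),\qquad \gr^nE=\RG(X,\pi_{2n}E)[2n].
\]
This filtration is complete. A circle action on $E$ induces the trivial action on $\pi_{2n}E$, and hence on the $G$-complex $\gr^nE$.

\begin{proposition}[{Bhatt--Lurie, Bhatt--Mathew}]\label{prop:BM}
We have $\gr^0P\simeq\RGp(X)$. There is an integer $c$ with the following properties. For all $n$ and all charts $A$, the map
\[
\varphi\colon\RG(A,\pi_{2n}T)\to\RG(A,\pi_{2n}Z_1)
\]
is a map of perfect $A$-complexes in cohomological degrees $[0,c]$. Its formation commutes with base change between charts, and it is an equivalence for $n\geq c$.
\end{proposition}

\begin{proof}
The graded pieces are identified with Nygaard-completed prismatic complexes in \cite[Section 6]{BL}. By \cite[Theorem 4.15]{BM}, regular rings are $F$-smooth. This means that the Nygaard completions may be omitted, and that the fiber of the displayed map has $p$-complete Tor-amplitude in degrees $\geq n+2$.

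A chart is a regular quotient of the $p$-completion of a polynomial ring over a power series ring over $W$. So its completed cotangent complex $\mathbb L$ over $\ZZ_p$ is a complex of finite projective modules in degrees $-1$ and $0$. Let $e$ bound the rank in degree $0$. Then each $(\wedge^i\mathbb L)[-i]$ is perfect and lies in degrees $[0,e]$. By \cite[Remark 5.5.8]{BL}, the source of $\varphi$ is the fiber of a map between two finite extensions of these complexes. So it is perfect, lies in degrees $[0,e+1]$, and commutes with base change between charts.

Modulo $p$, the sum over $n$ of the targets is obtained from the sum of the sources by inverting a class of weight $p$ and degree $0$ \cite[Proposition 2.6]{BM}. Thus the targets lie in degrees $\leq e+1$, and $F$-smoothness forces $\varphi$ to be an equivalence for $n\geq e+2$. The remaining claims about the targets follow from their periodicity modulo $p$ and their $p$-completeness.
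\end{proof}

Let $E$ be $T$ or $Z_1$, and let $\alpha$ be a virtual complex representation of $\TT$. The homotopy fixed point spectral sequence gives $\pi_{2n}(S^\alpha\otimes E)^{h\TT}$ a natural complete filtration, with graded pieces $\pi_{2i}E$ for $i\geq n-\dim_\CC\alpha$. By Lemma~\ref{lem:even} we also have exact sequences
\begin{equation}\label{eq:gysin}
0\to\pi_{2n}(S^{-\CC(p^r)}\otimes E)^{h\TT}\to\pi_{2n}E^{h\TT}\to\pi_{2n}E^{hC_{p^r}}\to0.
\end{equation}

\begin{corollary}\label{cor:bounds}
For each of the five functors $E$, the complexes $\RG(X,\pi_{2n}E)$ are bounded uniformly in $n$. So $\Fil^nE$ is bounded below, and its connectivity tends to infinity with $n$. For a chart $A$, each $\THH_j(A)$ is a finitely generated $A$-module, and the fiber of $\varphi\colon\THH(A)\to\THH(A)^{tC_p}$ is bounded above.
\end{corollary}

\begin{proof}
The uniform bound follows from Proposition~\ref{prop:BM}, the filtrations just described, and \eqref{eq:gysin}. Only finitely many graded pieces contribute to $\THH_j(A)$, and they are perfect. Finally, $\varphi$ is an equivalence on $\RG(A,\tau_{\geq2c}-)$, and the quotients by these terms are bounded above.
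\end{proof}

We also need the \'etale comparison theorem. Let $\FF_p(n)$ denote mod $p$ syntomic cohomology. There is a natural multiplicative map $\FF_p(n)(X)\to\RG(X,\pi_{2n}P)/p$.

\begin{theorem}[{\cite[Construction 2.7, Remark 2.10, Theorem 5.1]{BM}}]\label{thm:etale}
There is a class $v_1\in H^0(\FF_p(p-1)(\ZZ))$ and a natural multiplicative equivalence
\[
\Big(\bigoplus_n\FF_p(n)(X)\Big)[v_1^{-1}]\simeq\bigoplus_n\RG_{\mathrm{et}}(X[1/p],\mu_p^{\otimes n}).
\]
On $\cQ$, the image of $v_1$ generates the ideal $\ker(\pi_*P\to\pi_*Z_1)$ modulo $p$.
\end{theorem}

\section{Computation of twisted THH of regular rings}\label{sec:comp}

In this section we first compute twisted THH when the fixed points are isolated. We then show that, for arbitrary fixed schemes, it can be recovered in high degrees from classical THH with its group actions.

\subsection{Twisted B\"okstedt periodicity}

The proof below uses THH relative to a spherical polynomial ring, an idea taken from \cite[Section 11]{BMS} and \cite{KN}.

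\begin{proof}[Proof of Theorem~\ref{thm:period}]
The ring $\THH(A;\sigma)$ is the product of its localizations at the maximal ideals containing $I_\sigma$, and these ideals are $\sigma$-stable. So assume that $A$ is local, with maximal ideal $\fm\supseteq I_\sigma$ and perfect residue field $\kappa$ of characteristic $p$.

Choose regular parameters $x_1,\dots,x_d$, and let $J=(\sigma x_i-x_i)_i$. The ring $A/\fm^N$ is generated by the $x_i$ and the $p^N$th powers, and $\sigma$ fixes the latter. Hence $I_\sigma\subseteq J+\fm^N$ for all $N$, and so $I_\sigma=J$. Since $A/J$ is Artinian, the elements $\sigma x_i-x_i$ form a regular sequence.

Map $\Sph[x]=\Sph[x_1,\dots,x_d]$ to $A$, and put $A^e=A\otimes_{\Sph[x]}A$. Then
\[
A_\sigma\otimes_{A\otimes A}A^e\simeq A_\sigma\otimes_{\Sph[x]\otimes\Sph[x]}\Sph[x]
\]
is the Koszul complex on the $\sigma x_i-x_i$. It is therefore the discrete ring $A/I_\sigma$. The resulting map $A^e\to A/I_\sigma$ is determined by its effect on $\pi_0$, so it factors through the multiplication $A^e\to A$. Thus
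\[
\THH(A;\sigma)\simeq A/I_\sigma\otimes_{A^e}A\simeq A/I_\sigma\otimes_A\THH(A/\Sph[x]).
\]

Since $\kappa\simeq A\otimes_{\Sph[x]}\Sph$, base change along $A/I_\sigma\to\kappa$ turns this algebra into $\THH(\kappa)$. Its homotopy ring is $\kappa[u]$ \cite{Bok,HM}. So the minimal free resolution of $\THH(A;\sigma)$ over the Artinian local ring $A/I_\sigma$ has one generator in each even degree $\geq0$, and no others. Its differential is zero. By Nakayama's lemma, the powers of a lift of $u$ form a basis.
\end{proof}

\begin{example}
For complex conjugation on $\ZZ[i]$ we get $\THH_*(\ZZ[i];\sigma)\cong(\ZZ[i]/2)[u]$. In particular the unit of twisted THH need not be injective on homotopy. So the counit discussed in \cite[Section 5.3]{VN} cannot exist in general, even by a non-simplicial construction.
\end{example}

\subsection{The twisted Segal conjecture}

\begin{theorem}\label{thm:segal}
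Let $\tau$ be any automorphism of a chart $A$. Then each $\THH_j(A;\tau)$ is a finitely generated $A/I_\tau$-module, and the fiber of $\varphi\colon Y_1(A_\tau)\to Y_p(A_\tau)^{tC_p}$ is bounded above.
\end{theorem}

\begin{proof}
For an $A\otimes A$-algebra $D$, let $\Xi(D)$ be the fiber of $\varphi\colon Y_1(D)\to Y_p(D)^{tC_p}$. It is a $Y_1(D)$-module. We claim that
\[
\Xi(D)\otimes_DD'\simeq\Xi(D')
\]
as $D'$-modules whenever $D'$ is a $D$-algebra which is perfect as a $D$-module. The corresponding statement for $Y_1$ is clear. For a $D$-module $N$, the Tate diagonal gives a natural map
\[
Y_p(D)^{tC_p}\otimes_DN\to\big(Y_p(D)\otimes_{D^{\otimes p}}N^{\otimes p}\big)^{tC_p}.
\]
The target is exact in $N$, because the cross terms of $N^{\otimes p}$ are induced \cite[Proposition III.1.1]{NS}. The map is an equivalence for $N=D$, and hence for all perfect $N$. For $N=D'$ the target is $Y_p(D')^{tC_p}$. This proves the claim.

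The $A\otimes A$-algebra $A/I_\tau$ is a quotient of both $A_\tau$ and $A_{\mathrm{id}}$. It is perfect over each of them because $A$ is regular. So for every finitely generated $A/I_\tau$-module $N$,
\[
\Xi(A_\tau)\otimes_AN\simeq\Xi(A_{\mathrm{id}})\otimes_AN,\qquad Y_1(A_\tau)\otimes_AN\simeq\THH(A)\otimes_AN.
\]
By Corollary~\ref{cor:bounds}, the first module is bounded above and the second has finitely generated homotopy groups. The same properties hold with $N$ replaced by the Koszul complex on generators of $I_\tau$, since that complex is a finite extension of shifts of such modules. These generators vanish in $\pi_0Y_1(A_\tau)$. So every $Y_1(A_\tau)$-module is a retract of its tensor product with the Koszul complex, and the theorem follows.
\end{proof}

For the rest of this section and the next, fix $\sigma\neq1$ in $G$ and put $C=\langle\sigma\rangle$. Given a character $\psi\colon C\to\TT$ and a spectrum $U$ with $G\times\TT$-action, let $U^\psi$ denote $U$ with $C$ acting through the graph of $\psi$. By property (c), there is a faithful $\psi$ such that
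\[
Y_{|C|}(X;\sigma)\simeq\THH(X)^\psi.
\]
We fix this $\psi$ as well.

\begin{corollary}\label{cor:descend}
The spectrum $\THH(X;\sigma)$ is bounded below and has homotopy groups of finite length. If $\THH(X)^\psi$ is admissible, then so is $\THH(X;\sigma)$, and
\[
\lambda_C(\THH(X)^\psi)=\lambda_1(\THH(X;\sigma)).
\]
\end{corollary}

\begin{proof}
Let $m<|C|$ be a power of $p$. By (b) and Theorem~\ref{thm:segal}, the homotopy sheaves underlying $Y_m(X;\sigma)$ are coherent on $X^{\sigma^m}$, which is proper over an Artinian quotient of $R$. So $Y_m(X;\sigma)$ is bounded below with homotopy groups of finite length. The same theorem gives a $C_m$-equivariant, $F$-semilinear equivalence
\[
\tau_{\geq b}Y_m(X;\sigma)\simeq\tau_{\geq b}Y_{pm}(X;\sigma)^{tC_p}
\]
for large $b$. By Proposition~\ref{prop:adm}, admissibility of $Y_{pm}(X;\sigma)$ therefore implies admissibility of $Y_m(X;\sigma)$, with the same value of $\lambda$. Now descend to $m=1$.
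\end{proof}

\section{The Lefschetz formula}\label{sec:lef}

It remains to compare $\THH(X)^\psi$ with $\RGp(X)$. We first replace $\THH(X)$ by $\Fil^0Z_r$, for any $r$. We then use the free action on $X[1/p]$ to produce a Tate cohomology class when $r$ is large. This class makes the spectral sequence of $\Fil^0Z_r$ collapse.

\subsection{Passing to Tate constructions}

\begin{proposition}\label{prop:climb}
For $r\geq1$, the complex $\gr^0Z_r$ is stably finite. If $(\Fil^0Z_r)^\psi$ is admissible, then so is $\THH(X)^\psi$, and they have the same value of $\lambda_C$.
\end{proposition}

\begin{proof}
We use the zigzag
\[
\THH(X)=\Fil^0V_0\xrightarrow{\varphi}\Fil^0Z_1\leftarrow\Fil^0V_1\xrightarrow{\varphi}\Fil^0Z_2\leftarrow\cdots,
\]
whose leftward maps are the canonical ones. We make each $\varphi$ linear by restricting scalars along $F$. For the second assertion it suffices to show that each cofiber is admissible with $\lambda_C=0$.

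Let $Q_{r,n}$ be the cone of $\RG(X,\pi_{2n}V_r)\to\RG(X,\pi_{2n}Z_{r+1})$. By Proposition~\ref{prop:BM}, the complex $Q_{0,n}$ vanishes for $n\geq c$, and it is the cohomology of an equivariant perfect complex on the $p$-adic completion of $X$. Grothendieck's existence and comparison theorems let us apply Lemma~\ref{lem:coh} to its cohomology sheaves. So $Q_{0,n}$ is stably finite with trace zero.

By \eqref{eq:gysin} and the filtrations on its first two terms, $Q_{r,n}$ is built by finitely many cones from the $Q_{0,i}$ with $n\leq i<c$. So it too is stably finite with trace zero, and it vanishes for $n\geq c$. The cofiber of $\Fil^0V_r\to\Fil^0Z_{r+1}$ is a finite extension of the $Q_{r,n}[2n]$, on which $\TT$ acts trivially. It is therefore admissible with $\lambda_C=0$.

For $r\geq1$, the norm sequence gives a fiber sequence $T_{hC_{p^r}}\to\tau_{\geq0}V_r\to\tau_{\geq0}Z_r$ on $\cQ$. So the fiber of $\Fil^0V_r\to\Fil^0Z_r$ is $\THH(X)_{hC_{p^r}}$. The preimage of the graph of $\psi|_{C_p}$ under $G\times\TT\to G\times\TT/C_{p^r}$ is cyclic of order $p^{r+1}$, since it projects injectively to $\TT$. By Lemma~\ref{lem:orbit}, this fiber is admissible with $\lambda_C=0$.

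The norm sequence also gives $0\to\pi_0T\to\pi_0V_r\to\pi_0Z_r\to0$. The complexes $\gr^0T=\RG(X,\cO_X)$ and $Q_{r,0}$ are stably finite. The first assertion follows by induction along the zigzag.
\end{proof}

\subsection{A Tate cohomology class}

The cofiber sequence $P\to P_r\to\Sigma^2Z_r$ consists of even functors, so it gives exact sequences
\begin{equation}\label{eq:Pr}
0\to\pi_{2n}P\to\pi_{2n}P_r\to\pi_{2n-2}Z_r\to0.
\end{equation}
Write $\partial$ for the connecting maps which they induce on Tate cohomology after applying $\RG(X,-)$.

\begin{proposition}\label{prop:theta}
For large $r$ there is a class $\theta\in\tH^{-1}(G,\RG(X,\pi_{-2}Z_r))$ with $\partial\theta=1$, which lifts to $\pi_{-1}(\Fil^{-1}Z_r/\Fil^1Z_r)^{tG}$.
\end{proposition}

\begin{proof}
We first show that $E=\RG_{\mathrm{et}}(X[1/p],\FF_p)$ has $E^{tG}\simeq0$. The action on $X[1/p]$ is free, so $E^{hG}\simeq\RG_{\mathrm{et}}(X[1/p]/G,\FF_p)$. The residue fields of $R[1/p]$ have $p$-cohomological dimension at most $\dim R+1$ \cite{GO}. Hence every scheme of finite type over $R[1/p]$ has finite $p$-cohomological dimension \cite[Corollary 3.29]{CM}. So $E$ and $E^{hG}$ are bounded, and $\tH^j(G,E)=0$ for large $j$. Up to a shift and free modules, $E$ is a single $\FF_p[G]$-module. Such a module is free once one of its Tate cohomology groups vanishes \cite[Chapter IX]{Se79}. So $E^{tG}\simeq0$.

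The $p$th power maps $S^{\CC(p^r)}\to S^{\CC(p^{r+1})}$ give a sequence $P\to P_1\to P_2\to\cdots$. Put $\cL_n=\colim_r\pi_{2n}P_r$. On a ring in $\cQ$, choose a complex orientation $t\in\pi_{-2}T^{h\TT}$, and let $e_r\in\pi_0P$ be the Euler class $[p^r](t)$ divided by the unit $t$. Then
\[
\pi_*Z_r=\pi_*P/e_r,\qquad\pi_*P_r=e_r^{-1}\pi_*P.
\]
The power series $[p](y)/y$ has constant term $p$. So $e_r$ divides $e_{r+1}$, and $e_{r+1}/e_r$ lies in $(p,e_1)$ for $r\geq1$. Thus $e_1$ acts invertibly on the derived quotient $\cL_n/p$. By Theorem~\ref{thm:etale}, the class $v_1$ acts invertibly on $\bigoplus_n\RG(X,\cL_n)/p$, and each summand is an equivariant $E$-module. Its Tate cohomology therefore vanishes. Since $\tH^*(G,\RG(X,\cL_n))$ is killed by $|G|$, it vanishes too.

Tate constructions commute with filtered colimits of uniformly bounded above spectra. Taking $n=0,1$, we conclude that
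\[
\colim_r\,(\Fil^0P_r/\Fil^2P_r)^{tG}\simeq0.
\]
So the unit of $(\Fil^0P/\Fil^2P)^{tG}$ dies for large $r$. By \eqref{eq:Pr} there is a fiber sequence
\[
\Sigma(\Fil^{-1}Z_r/\Fil^1Z_r)\to\Fil^0P/\Fil^2P\to\Fil^0P_r/\Fil^2P_r.
\]
Lift the unit to the Tate construction of the first term, and let $\theta$ be the image of this lift in $\pi_{-1}(\gr^{-1}Z_r)^{tG}$.
\end{proof}

\subsection{The twisted spectral sequence}

Fix $r$ and $\theta$ as in Proposition~\ref{prop:theta}, and write $Z=Z_r$. For the subgroup $C_p\leq C$, put
\[
\cH_n=\tH^*(C_p,\RG(X,\pi_{2n}Z)),\qquad\cH=\bigoplus_{n\in\ZZ}\cH_n.
\]
The ring $\cH$ is graded commutative with respect to the cohomological degree $*$, and $\theta$ restricts to a class of degree $-1$ in $\cH_{-1}$. Let $\iota$ be the map on Tate cohomology induced by $P\to Z$, and let $\cK=\bigoplus\cK_n\subseteq\cH$ be its image. Since \eqref{eq:Pr} is a sequence of $\pi_*P$-modules,
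\begin{equation}\label{eq:split}
\partial(\theta\cdot\iota y)=y.
\end{equation}
This identity holds for $G$ as well as for $C_p$. In particular $\iota$ is injective for both groups.

Let $J=\ker(\pi_*P\to\pi_*Z)$. It is an invertible ideal, and $J^{-1}=\pi_*P_r$. Its powers form the filtration of the homotopy fixed point spectral sequence for $P\simeq Z^{h\TT}$. So, naturally on $\cQ$,
\[
\bigoplus_{i\in\ZZ}J^i/J^{i+1}=\pi_*Z[s^{\pm1}],
\]
where $s$ generates $H^2(B\TT;\ZZ)$. The connecting maps of the extensions $J^i/J^{i+2}$ form a derivation $\beta$ of $\cH[s^{\pm1}]$. Define a derivation $B\colon\cH_n\to\cH_{n+1}$ by $\beta(h)=B(h)s$, and put $\nu=\beta(s^{-1})$. Then
\begin{equation}\label{eq:B}
B(\cK)=0,\qquad\iota\partial(h)=\beta(s^{-1}h)=\nu h+B(h),\qquad B(\theta)=1-\nu\theta.
\end{equation}

\begin{lemma}\label{lem:free}
The class $\nu$ is a nilpotent element of $\cK$, and $\cH$ is a free $\cK$-module with basis $1,\theta$. Thus $\cH_n=\cK_n\oplus\theta\cK_{n+1}$.
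\end{lemma}

\begin{proof}
We have $\nu=\iota\partial(1)\in\cK$. By naturality, $\nu$ is pulled back from $H^1\RG(X_0,\pi_2Z)$, where $X_0$ is $\Spec\ZZ_p$ or $\Spec\FF_p$. Corollary~\ref{cor:bounds}, applied to $X_0$, shows that this class is nilpotent.

The Leibniz rule and \eqref{eq:B} give
\[
h=\iota\partial(\theta h)+\theta\cdot\iota\partial(h)-\theta\nu h.
\]
So $\cH=\cK+\theta\cK+\nu\cH$, and iterating gives $\cH=\cK+\theta\cK$. Suppose that $y+\theta y'=0$ with $y,y'\in\cK$. Applying $B$ gives $(1-\nu\theta)y'=0$. Since $\nu\theta$ is nilpotent, $y'=0$ and then $y=0$.
\end{proof}

The filtered spectra $(\Fil^\bullet Z)^{tC_p}$ and $((\Fil^\bullet Z)^\psi)^{tC_p}$ both have $\cH$ as the first page of their spectral sequences, since $\TT$ acts trivially on the graded pieces. Call their first differentials $\delta$ and $\delta^\psi$. Both map $\cH_n$ to $\cH_{n+1}$. Let $\xi\in\tH^2(C_p,\ZZ)$ be the first Chern class of $\psi|_{C_p}$. It is a unit in Tate cohomology because $\psi$ is faithful.

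\begin{lemma}\label{lem:diff}
We have $\delta^\psi=\delta\pm\xi B$. Moreover, $\delta(\theta\cK)\subseteq\theta\cK$.
\end{lemma}

\begin{proof}
Both differentials are induced by the $\TT$-equivariant $k$-invariant $\pi_{2n}Z\to\Sigma^3\pi_{2n+2}Z$, formed in the category of functors from $\cQ$ to spectra. Its source and target have trivial actions. Let $\mathcal M$ be the spectrum of maps from $\pi_{2n}Z$ to $\pi_{2n+2}Z$ in that category. It is a $\ZZ$-module through the target, and it has no homotopy in positive degrees. So the $k$-invariant lies in
\[
\pi_{-3}(\mathcal M^{B\TT})=\pi_{-3}\mathcal M\oplus s\cdot\pi_{-1}\mathcal M.
\]
Write it as $a+sb$. Taking homotopy fixed points shows that $\pm b$ classifies the extension
\[
0\to\pi_{2n+2}Z\cdot s\to\pi_{2n}(\tau_{[2n,2n+2]}Z)^{h\TT}\to\pi_{2n}Z\to0.
\]
This is the degree $2n$ part of $J^0/J^2$. Hence $b$ induces $\pm B$. Restriction along the trivial character of $C_p$ sends $s$ to $0$, and restriction along $\psi$ sends it to $\xi$. This proves the formula.

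The differential $\delta$ is a derivation, because the filtration is multiplicative. It preserves $\cK$, because $\Fil^\bullet P\to\Fil^\bullet Z$ is $G$-equivariant. It kills $\theta$, by the lifting property in Proposition~\ref{prop:theta}. So it preserves $\theta\cK$.
\end{proof}

We can now make the comparison.

\begin{theorem}\label{thm:collapse}
There is a $C/C_p$-equivariant equivalence of $\Sph_W$-modules
\[
\big((\Fil^0Z)^\psi\big)^{tC_p}\simeq\RGp(X)^{tC_p}.
\]
\end{theorem}

\begin{proof}
For $y\in\cK$, Lemma~\ref{lem:diff} and \eqref{eq:B} give
\[
\delta^\psi(\theta y)\equiv\pm\xi(1-\nu\theta)y\equiv\pm\xi y\pmod{\theta\cK}.
\]
By Lemma~\ref{lem:free}, it follows that $\delta^\psi$ is injective on $\theta\cK$ and that
\[
\cH_n=\delta^\psi(\theta\cK_n)\oplus\theta\cK_{n+1}
\]
for all $n\in\ZZ$. Since $(\delta^\psi)^2=0$, the kernel of $\delta^\psi$ on $\cH_n$ is exactly the first summand. Thus the complex
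\[
\cH_0\xrightarrow{\delta^\psi}\cH_1\xrightarrow{\delta^\psi}\cH_2\to\cdots
\]
has cohomology only at $\cH_0$, and that cohomology is a complement of $\theta\cK_1$ in $\cH_0$.

This complex is the first page of the spectral sequence for $((\Fil^0Z)^\psi)^{tC_p}$. The connectivity of $\Fil^nZ$ tends to infinity, so the inverse limits of its homotopy orbits and homotopy fixed points both vanish. The spectral sequence therefore converges conditionally. Its second page has a single column, so it converges strongly. Hence the projection to $\gr^0Z$ maps $\pi_*((\Fil^0Z)^\psi)^{tC_p}$ isomorphically onto a complement of $\theta\cK_1$.

The class $\theta$ is restricted from $G$, so it comes from $((\gr^{-1}Z)^{tC_p})^{h(C/C_p)}$. Multiplication by $\theta$ therefore defines a $C/C_p$-equivariant, $\Sph_W$-linear map
\[
\Sigma^{-1}(\gr^1P)^{tC_p}\to(\gr^0Z)^{tC_p}.
\]
By \eqref{eq:split} it is injective on homotopy, so its cofiber has homotopy $\cH_0/\theta\cK_1$. We have just shown that $((\Fil^0Z)^\psi)^{tC_p}$ maps to this cofiber by an equivalence. By Lemma~\ref{lem:free} and the injectivity of $\iota$, so does $(\gr^0P)^{tC_p}=\RGp(X)^{tC_p}$.
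\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
The complex $\RGp(X)$ is bounded by Corollary~\ref{cor:bounds}. By \eqref{eq:split}, its Tate cohomology for $G$ embeds in that of $\gr^0Z$. So it is stably finite by Proposition~\ref{prop:climb}, and part (1) follows from Proposition~\ref{prop:lattice}.

In particular, $\RGp(X)$ is admissible for $C$. Apply Theorem~\ref{thm:collapse}, Proposition~\ref{prop:climb}, and Corollary~\ref{cor:descend} in turn. They show that the spectra below are admissible and that
\[
\Tr(\sigma\mid\RGp(X))=\lambda_C\big((\Fil^0Z)^\psi\big)=\lambda_C(\THH(X)^\psi)=\lambda_1(\THH(X;\sigma)).\qedhere
\]
\end{proof}

\subsection{Intersection numbers}

We recall the localized intersection number from \cite[Sections 3.2 and 5.1]{KS}. Suppose that $R=W$ and that $X$ is flat over $W$. Let $\cT_q$ be the $q$th Tor sheaf of the diagonal and the graph of $\sigma$ in $X\times_WX$. It is a coherent sheaf on $X^\sigma$. Kato and Saito construct a closed subscheme, supported on the nonsmooth locus of $X$, and a line bundle on it which is trivial on the reduction. For large $q$, the sheaf $\cT_q$ lives on this subscheme, and $\cT_{q+2}$ is its twist by this line bundle. The localized intersection number is $\chi(\cT_q)-\chi(\cT_{q+1})$ for large even $q$, where $\chi$ is the alternating sum of the lengths of the cohomology groups.

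\begin{proof}[Proof of Theorem~\ref{thm:main}, part (3)]
Write $Y=\THH(X;\sigma)$. If $X^\sigma$ is finite, then $\pi_*Y=\cO(X^\sigma)[u]$ by Theorem~\ref{thm:period}, which gives the first case.

If $R=k$, multiplication by $u\in\THH_2(k)$ gives a cofiber sequence $\Sigma^2Y\to Y\to\HH(X/k;\sigma)$. The last term is a perfect $k$-complex whose Euler characteristic is the intersection number. So for large even $j$ this number is $\len\pi_jY-\len\pi_{j+1}Y$, which gives the second case.

Now let $R=W$, with $X$ flat, and put
\[
Y''=Y\otimes_{\THH(W)}W=\HH(X/W;\sigma).
\]
Its homotopy sheaves are the $\cT_q$. Filter them by the powers of the nilradical. For large $q$ the graded pieces depend only on the parity of $q$. So the homotopy groups of $Y''$ have bounded length, and $\lambda_1(Y'')$ is the localized intersection number.

To compare $Y$ with $Y''$, map $\Sph[z]$ to $W$ by $z\mapsto p$. The ring $\Lambda=W\otimes_{\Sph[z]}\THH(\Sph[z])$ has homotopy $W$ in degrees $0$ and $1$ only. Moreover $\THH(W)\otimes_\Lambda W=\THH(W/\Sph[z])$ has homotopy ring $W[u]$ \cite[Proposition 11.10]{BMS}. So for $Y'=Y\otimes_\Lambda W$ there are cofiber sequences
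\[
\Sigma^{-1}Y'\to\Sigma Y'\to Y,\qquad\Sigma^2Y'\xrightarrow{u}Y'\to Y''.
\]
All these spectra are bounded below with homotopy groups of finite length. Write $S_N$ for the alternating sum of the lengths in degrees $\leq N$. The lengths for $Y$ and $Y''$ are bounded, so the two long exact sequences give
\[
S_N(Y)=S_{N+1}(Y')-S_{N-1}(Y')+O(1)=S_{N+1}(Y'')+O(1).
\]
Hence $\lambda_1(Y)=\lambda_1(Y'')$.
\end{proof}

\section{Further computations}\label{sec:further}

In this section we specialize to an extension $L/L_0$ as in Corollary~\ref{cor:artin}. For $\sigma\neq1$, write $i(\sigma)=\len(\cO_L/I_\sigma)$.

\subsection{The Artin representation}

The Artin character $a_G$ is defined by $a_G(\sigma)=-i(\sigma)$ for $\sigma\neq1$, together with $\langle a_G,1\rangle=0$ \cite[Chapter VI]{Se79}.

\begin{proof}[Proof of Corollary~\ref{cor:artin}]
Apply Theorem~\ref{thm:main} with $R=\cO_{L_0}$. Proposition~\ref{prop:lattice} allows us to take $m$ odd. Then the character of $M$ agrees with $a_G$ away from the identity. Their difference is a multiple of the regular character, and pairing with the trivial character shows that the multiple is the rank $n$ of $M^G$. Every irreducible character $\chi$ satisfies
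\[
\langle a_G,\chi\rangle=\frac1{|G|}\sum_{\sigma\neq1}i(\sigma)\big(\chi(1)-\operatorname{Re}\chi(\sigma)\big)\geq0.
\]
So $M[1/p]$ contains a free summand of rank $n$. A complement has character $a_G$. It has no invariants, and hence no further free summand.
\end{proof}

\begin{remark}
The proof uses neither Artin's theorem nor the Hasse--Arf theorem. It produces a representation over $W[1/p]$, and so it also recovers Fontaine's rationality theorem \cite{Fon} for these extensions.
\end{remark}

\subsection{The K-theory of twisted group rings}

Let a finite $p$-group $H$ act on a commutative ring $A$. For an $H$-set $\Omega$, let $A\rtimes\Omega$ be the linear category with objects $\Omega$, in which the morphisms from $\omega$ to $\omega'$ are $\bigoplus_{h\omega=\omega'}Ah$. For $\Omega=H/H'$ it is equivalent to the ring $A\rtimes H'$. For $E=K$, $\TC$, or $\THH$, let $\Phi^HE(A)$ be the $p$-completed cofiber of
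\[
\colim_{H/H',\ H'\neq H}E(A\rtimes H/H')\to E(A\rtimes H),
\]
where the colimit is over the orbit category of proper subgroups.

For trivial actions, results of the following kind are due to L\"uck, Reich, Rognes, and Varisco \cite{LRRV} and to Hesselholt and Nikolaus \cite{HN}. We follow their method.

\begin{proposition}\label{prop:TC}
For $H\neq1$ there is an equivalence
\[
\Phi^H\TC(A)\simeq\bigoplus_{\langle\sigma\rangle=H}\big(\Sigma\THH(A;\sigma)_{h\TT}\big)^\wedge_p.
\]
\end{proposition}

\begin{proof}
The cyclic bar construction of $A\rtimes\Omega$ splits according to the conjugacy class of the product of the group elements. The summand for the class of $\sigma$ is the homotopy orbit spectrum of $\THH(A;\sigma)\otimes\Omega^\sigma_+$ under the centralizer of $\sigma$. The colimit replaces $\Omega$ by the universal space for the family of proper subgroups. Its $\sigma$-fixed points are empty if $\sigma$ generates $H$, and contractible otherwise. Hence, up to $p$-completion,
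\[
\Phi^H\THH(A)\simeq\bigoplus_{\langle\sigma\rangle=H}\THH(A;\sigma)_{hH}.
\]

The summand of a generator $\sigma$ is the quotient by $H$ of the levelwise smash product of the twisted cyclic bar construction with $(E_\bullet H)_+$. Here the cyclic operator on both factors is twisted by $\sigma$. So its circle action is the residual action of $\TT/H$. By Lemma~\ref{lem:orbit}, the cyclotomic spectrum $U=\Phi^H\THH(A)$ has $U^{tC_p}\simeq0$. Thus $U^{t\TT}\simeq0$ and $\TC(U)\simeq U^{h\TT}\simeq\Sigma U_{h\TT}$ after $p$-completion \cite[Section II.4]{NS}. Finally, $\TC/p$ commutes with colimits of connective cyclotomic spectra \cite[Theorem 2.7]{CMM}, so $\TC(U)^\wedge_p\simeq\Phi^H\TC(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Each $\cO_L\rtimes H'$ is a finite $W$-algebra which is local with residue field $k$. For such an algebra, the cofiber of the $p$-completed cyclotomic trace is the same as for $k$ \cite{HM}. This cofiber is zero because $k$ is algebraically closed. So $\Phi^HK(\cO_L)\simeq\Phi^H\TC(\cO_L)$, and Proposition~\ref{prop:TC} makes its homotopy groups $W$-modules.

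By Theorem~\ref{thm:period}, the homotopy orbit spectral sequence for $\THH(\cO_L;\sigma)_{h\TT}$ is concentrated in even degrees and collapses. In degree $2n-2$ it has $n$ copies of $\cO_L/I_\sigma$. Proposition~\ref{prop:TC} now gives the stated lengths. The last assertion is the formula $\sum_{\sigma\neq1}i(\sigma)$ for the valuation of the different \cite[Chapter IV, Proposition 4]{Se79}.
\end{proof}

\begin{thebibliography}{ABGHLM}

\bibitem[Abe]{Abe} T.~Abe, \emph{On the Serre conjecture for Artin characters in the geometric case}, arXiv:2405.19601.

\bibitem[AGHKK]{AGHKK} K.~Adamyk, T.~Gerhardt, K.~Hess, I.~Klang, and H.~J.~Kong, \emph{Computational tools for twisted topological Hochschild homology of equivariant spectra}, Topology Appl. \textbf{316} (2022).

\bibitem[ABGHLM]{twTHH} V.~Angeltveit, A.~J.~Blumberg, T.~Gerhardt, M.~A.~Hill, T.~Lawson, and M.~A.~Mandell, \emph{Topological cyclic homology via the norm}, Doc. Math. \textbf{23} (2018), 2101--2163.

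\bibitem[BL]{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BM]{BM} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi \textbf{11} (2023), e1.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.

\bibitem[B\"ok]{Bok} M.~B\"okstedt, \emph{The topological Hochschild homology of $\ZZ$ and $\ZZ/p$}, preprint, Bielefeld, 1985.

\bibitem[CGK]{CGK} D.~Chan, T.~Gerhardt, and I.~Klang, \emph{Trace methods for equivariant algebraic K-theory}, arXiv:2505.11327.

\bibitem[CGKW]{CGKW} D.~Chan, M.~Gotliboym, I.~Klang, and N.~Wisdom, \emph{Computations in equivariant topological Hochschild homology}, arXiv:2608.11376.

\bibitem[CM]{CM} D.~Clausen and A.~Mathew, \emph{Hyperdescent and \'etale K-theory}, Invent. Math. \textbf{225} (2021), 981--1076.

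\bibitem[CMM]{CMM} D.~Clausen, A.~Mathew, and M.~Morrow, \emph{K-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021), 411--473.

\bibitem[Fon]{Fon} J.-M.~Fontaine, \emph{Groupes de ramification et repr\'esentations d'Artin}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 337--392.

\bibitem[GO]{GO} O.~Gabber and F.~Orgogozo, \emph{Sur la $p$-dimension des corps}, Invent. Math. \textbf{174} (2008), 47--80.

\bibitem[Hes]{Hes} L.~Hesselholt, \emph{Galois cohomology of Witt vectors of algebraic integers}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 551--557.

\bibitem[HM]{HM} L.~Hesselholt and I.~Madsen, \emph{On the K-theory of finite algebras over Witt vectors of perfect fields}, Topology \textbf{36} (1997), 29--101.

\bibitem[HN]{HN} L.~Hesselholt and T.~Nikolaus, \emph{Topological cyclic homology}, Handbook of Homotopy Theory, CRC Press, 2020.

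\bibitem[KS04]{KS} K.~Kato and T.~Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES \textbf{100} (2004), 5--151.

\bibitem[KS13]{KS2} K.~Kato and T.~Saito, \emph{Ramification theory for varieties over a local field}, Publ. Math. IH\'ES \textbf{117} (2013), 1--178.

\bibitem[Kat]{Katz} N.~M.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986), 69--106.

\bibitem[KMN]{KMN} A.~Krause, J.~McCandless, and T.~Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem[KN]{KN} A.~Krause and T.~Nikolaus, \emph{B\"okstedt periodicity and quotients of DVRs}, Compos. Math. \textbf{158} (2022), 1683--1712.

\bibitem[LMa]{LMa} A.~Lindenstrauss and I.~Madsen, \emph{Topological Hochschild homology of number rings}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2179--2204.

\bibitem[LMc]{LMc} A.~Lindenstrauss and R.~McCarthy, \emph{On the Taylor tower of relative K-theory}, Geom. Topol. \textbf{16} (2012), 685--750.

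\bibitem[LT]{LT} R.~Lipshitz and D.~Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers}, J. Eur. Math. Soc. \textbf{18} (2016), 281--325.

\bibitem[LRRV]{LRRV} W.~L\"uck, H.~Reich, J.~Rognes, and M.~Varisco, \emph{Assembly maps for topological cyclic homology in group algebras}, J. Reine Angew. Math. \textbf{755} (2019), 247--277.

\bibitem[Lur]{Lurie} J.~Lurie, \emph{Elliptic cohomology II: Orientations}, preprint, 2018.

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[Ser60]{Se60} J.-P.~Serre, \emph{Sur la rationalit\'e des repr\'esentations d'Artin}, Ann. of Math. (2) \textbf{72} (1960), 405--420.

\bibitem[Ser79]{Se79} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[VN]{VN} D.~Van Niel, \emph{The algebraic structure of twisted topological Hochschild homology}, arXiv:2602.02423.

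\end{thebibliography}

\end{document}
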